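\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Algebraicity and uniformization of Levi-flat manifolds]{On the algebraicity and the transverse uniformization of chaotic Levi-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Que}{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\D{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\CP{\mathbb{CP}}
\def\Cont{\mathcal{C}}
\def\F{\mathcal{F}}
\def\GV{\mathrm{GV}}
\def\Sing{\mathrm{Sing}\,}
\def\PSL{\mathrm{PSL}}
\def\re{\mathrm{Re}\,}
\def\im{\mathrm{Im}\,}
\def\dbar{\overline{\partial}}
\def\ddb{i\partial\overline{\partial}}
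\def\eps{\varepsilon}

\begin{document}

\begin{abstract}
We prove that a compact Levi-flat CR 3-manifold without transverse invariant measure has a $\Cont^\infty$ Kodaira embedding exactly when it is a real analytic hypersurface of a projective surface. For any domain bounded by a Levi-flat without such a measure, we bound the Godbillon--Vey number of the boundary from below by a Chern number of the domain. Equality holds if and only if the Levi foliation is transversely projective, and both cases occur. We apply this to Levi-flats in ruled surfaces, tori and surfaces of Calabi--Yau type.
\end{abstract}

\maketitle

\section{Introduction}

We ask which closed 3-manifolds foliated by Riemann surfaces occur in complex geometry, and what this imposes on their dynamics. Throughout, a \emph{Levi-flat} is a compact, connected, orientable $\Cont^\infty$ Levi-flat CR 3-manifold. Following Canales \cite{Ca}, we call it \emph{chaotic} if its Levi foliation has no transverse invariant measure. The basic examples are the boundaries of holomorphic disc bundles with non-elementary holonomy.

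In finite regularity, projective embeddings are plentiful.

\begin{Thm*}[Ohsawa--Sibony \cite{OS}]
If a Levi-flat $M$ has a CR line bundle $L$ that is positive along the leaves, then for each finite $k$ the bundle $L$ is $\Cont^k$-ample: the $\Cont^k$ CR sections of its high powers embed $M$ in a projective space.
\end{Thm*}

Adachi \cite{A} showed that this fails for $k=\infty$, for certain bundles on the boundaries of certain disc bundles. His proof uses the ambient ruled surface, and he asked for an intrinsic argument. Our first result is that a smooth embedding produces an ambient surface.

\begin{Thm}\label{kodaira}
A chaotic Levi-flat has a $\Cont^\infty$-ample CR line bundle if and only if it is CR diffeomorphic to a real hypersurface of a smooth projective surface. Such a hypersurface is real analytic and is invariant under an algebraic foliation.
\end{Thm}

The smooth embedding problem thus becomes the problem, raised in \cite{Ca}, of classifying algebraic foliations with an invariant real hypersurface. All chaotic examples that we know in projective surfaces are \emph{transversely projective}: they have a foliated atlas whose transverse coordinate changes lie in $\PSL(2,\R)$. Our main result characterizes this property numerically. It involves only one side of the hypersurface, and the ambient surface is arbitrary.

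Let $D$ be a relatively compact domain in a complex surface whose boundary $M$ is a chaotic Levi-flat. We shall see that the Levi foliation extends to a singular holomorphic foliation $\F$ near $\overline D$. It has finitely many compact invariant curves $C_j\subset D$, with negative definite intersection matrix. After blowing up points of $D$, we assume that $\sum C_j$ has simple normal crossings. Let $N$ be the normal bundle of $\F$, and let $\Delta$ be the rational combination of the $C_j$ with $(N-\Delta)\cdot C_j=0$ for all $j$. A coorientation of the Levi foliation trivializes $N|M$, so the relative Chern number $(N-\Delta)^2\in\Q$ is defined. Let $\GV(M)$ be the Godbillon--Vey number of $M$, oriented as $\partial D$.

\begin{MainTheorem}
In this situation
\[
\GV(M)\ \geq\ 4\pi^2\,(N-\Delta)^2 ,
\]
and equality holds if and only if the Levi foliation of $M$ is transversely projective.
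\end{MainTheorem}

For a disc bundle of Euler number $e$, this is the classical formula $\GV=4\pi^2e$. Example \ref{exotic} gives domains whose boundary is chaotic and not transversely projective, so the inequality can be strict. In a compact surface the Godbillon--Vey numbers of the two sides cancel, and the criterion becomes cohomological.

\begin{Cor}\label{compact}
Let $M$ be a chaotic Levi-flat hypersurface of a compact complex surface $X$. Blow up and define $\Delta$ as above on both sides of $M$. Then $(N-\Delta)^2\le 0$ on $X$, and $M$ is transversely projective if and only if $(N-\Delta)^2=0$.
\end{Cor}

\begin{Thm}\label{surfaces}
Let $M$ be a Levi-flat hypersurface of a compact complex surface $X$.
\begin{enumerate}
\item If $X$ is a $\CP^1$-bundle over a curve and has no curve of negative self-intersection, and $M$ is chaotic, then $M$ is transversely projective.
\item $M$ is not chaotic if $X$ is a torus, or is projective of Picard number one.
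\item $M$ is not chaotic if $X$ is projective and $-(K_X+B)$ is nef for some effective $\Q$-divisor $B$ with $(X,B)$ klt.
\end{enumerate}
\end{Thm}

Case (3) contains the projective K3, Enriques, bielliptic, del Pezzo and toric surfaces. K3 surfaces do contain non-chaotic Levi-flats; see \cite{Le}.

\begin{Cor}\label{class}
\begin{enumerate}
\item A Levi-flat hypersurface of a del Pezzo surface or of a projective toric surface $X$ is the preimage of a Jordan curve under a fibration $X\to\CP^1$ by rational curves.
\item A Levi-flat hypersurface of a complex 2-torus is a translate of a real subtorus or contains an elliptic curve. If it is real analytic, its Levi foliation is defined by a closed meromorphic 1-form on the torus.
\end{enumerate}
\end{Cor}

For $X=\CP^2$, (1) is the non-existence conjecture recalled in \cite{A}; its analogue in higher dimension is due to Lins Neto \cite{LN} and Siu \cite{Siu}. A classification of real analytic Levi-flats in tori was stated by Ohsawa \cite{Oh}. His argument builds on an approach to the $\CP^2$ problem, which later papers such as \cite{A,Bri} treat as open. We do not use it.

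The closest earlier work is \cite{Ca}, which rests on Deroin--Kleptsyn \cite{DK} and Brunella \cite{Br3}. It shows that a real analytic chaotic Levi-flat in an algebraic surface has 1-convex complement, is tangent to a global foliation, and is not transversely affine. See also \cite{AB,DD}. Our analyticity proof adapts to non-compact leaves the formal principle for positive normal bundles \cite{CG}. The inequality is modelled on Simpson's Bogomolov inequality \cite{Si} for the Higgs bundle $N^{1/2}\oplus N^{-1/2}$, with a boundary condition like those of \cite{LoN,MW}. We also use an integration by parts due to Demailly \cite{De}. On closed manifolds, transverse hyperbolic metrics were obtained from positivity of $N^*$ by Brunella \cite{Br1} and Touzet \cite{To}.

The paper is arranged as follows. \S2 collects known facts. In \S3 we prove analyticity and Theorem \ref{kodaira}. In \S4 we prove the inequality. In \S5 we complete the proof of the Main Theorem and give the example. \S6 contains the applications and two questions.

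\section{Levi-flats and 1-convex surfaces}

\subsection{The normal bundle}
A Levi-flat has \emph{foliated charts} $(z,t)\in\D\times(-1,1)$, in which the CR functions are those holomorphic in $z$. The normal bundle $N=\C\otimes(TM/T\F)$ has local frames $\partial_t$, and we write a metric on it as $|\partial_t|=e^{-\psi}$.

\begin{Thm}[{\cite[Theorem 3.4]{Ca}}]\label{positive}
If $M$ is chaotic, $N$ has a smooth metric with $\psi_{z\bar z}>0$ in every foliated chart.
\end{Thm}

The proof in \cite{Ca} combines the negativity of Lyapunov exponents \cite{DK} with the Hahn--Banach theorem, and does not use analyticity. The condition is open, so the metric can be taken $\Cont^\infty$ on $M$.

If a real 1-form $\alpha$ defines $\F$ and $d\alpha=\eta\wedge\alpha$, then $\GV(M)=\int_M\eta\wedge d\eta$.

\subsection{1-convex surfaces}\label{convex}
Let $D$ be a connected 1-convex surface, and let $A$ be the union of its compact curves. We use the following standard facts.
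\begin{itemize}
\item[(a)] $A$ is compact, its intersection matrix is negative definite, and contracting it gives a normal Stein space \cite{Gr}. In particular $D$ has one end. A divisor supported on $A$ that has non-negative degree on each of its components is $\le0$.
\item[(b)] Meromorphic functions on a connected neighbourhood of the end extend to $D$ \cite{MP}.
\item[(c)] A real combination of line bundles with positive degree on every component of $A$ has a smooth metric that is positively curved near $A$ (cf.\ \cite{Gr}).
\item[(d)] Let $A'$ be the union of $A$ and a finite set. There is a smooth plurisubharmonic (psh) exhaustion $\varrho\ge0$ with zero set $A'$, such that $\varrho$ is strictly psh off $A$ and $\log\varrho$ is strictly psh off $A'$.
\end{itemize}
For (d), embed the Stein space properly in $\C^n$ and take $\varrho=(1+|\zeta|^2)\prod|\zeta-p|^2$, where $p$ runs over the image of $A'$.

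We also recall that a closed positive $(1,1)$-current with no mass on a compact irreducible curve has non-negative intersection number with that curve.

\section{Analyticity and algebraicity}

\begin{Prop}\label{surface}
Let $M$ be a chaotic Levi-flat and $\iota\colon M\to Z$ a $\Cont^\infty$ CR embedding in a complex manifold. Then $\iota(M)$ lies in a locally closed 2-dimensional complex submanifold of $Z$.
\end{Prop}

\begin{proof}
We use finite atlases of $M$ and of a neighbourhood of $\iota(M)$, and the metric of Theorem \ref{positive}. ``Uniform'' means independent of the point of $M$.

\emph{Step 1: charts.} Let $p\in M$, and translate a foliated chart so that $p=(0,0)$. Write
\[
\psi(z,0)=\re P(z)+\psi_{z\bar z}(p)|z|^2+O(|z|^3)
\]
with $P$ a quadratic polynomial. The vectors $\iota_z(p)$ and $\iota_t(p)$ are independent over $\C$. Let $(e_i)$ be an orthonormal basis of their hermitian orthogonal complement, and put
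\[
\Phi_p(z,w,v)=\iota(z,0)+w\,e^{P(z)}\iota_t(z,0)+\sum v_ie_i .
\]
This map is holomorphic, since $\iota_t$ is holomorphic in $z$. For a small uniform $\rho$ it is a chart of $Z$, with uniform bounds, on the polydisc of radius $3\rho$. The plaque of $p$ is $\{w=v=0\}$. Along it, $\partial_w$ is a section of $N$ of norm $e^{\re P-\psi}$. Hence, for a uniform $\theta<1$,
\begin{equation}\label{gain}
|\partial_w|=1\ \text{ at } z=0,\qquad |\partial_w|\le\theta^3\ \text{ on } |z|=\rho .
\end{equation}

In this chart $M$ is parametrized near the plaque as $(z,w(z,t),v(z,t))$, holomorphically in $z$, with $w(z,0)=0$, $w_t\neq0$ and $v=O(t^2)$. Put $\mathcal D=w_t^{-1}\partial_t$ and $a_{p,j}(z)=\mathcal D^jv(z,0)/j!$. These holomorphic functions are characterized by the property that, for every $k$, the surface
\[
\Gamma_{p,k}=\Big\{v=\sum_{j=2}^ka_{p,j}(z)w^j\Big\}
\]
contains $M$ up to an error $O(t^{k+1})$. Since $\iota$ is $\Cont^\infty$ and $M$ is compact, the numbers $A_j=\sup_p\sup_{|z|\le\rho}|a_{p,j}(z)|$ are finite. Put $B_k(r)=\max_{2\le j\le k}A_jr^{j-1}$.

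\emph{Step 2: there are $\eps,r_0>0$, independent of $k$, such that}
\begin{equation}\label{boot}
r\le r_0,\ \ B_k(r)\le\eps\quad\Longrightarrow\quad A_jr^{j-1}\le\theta^j\quad(2\le j\le k).
\end{equation}
Fix $p$ and $|z_0|=\rho$, and let $q=\Phi_p(z_0,0,0)$. Use primes for the coordinates of $\Phi_q$, and rescale:
\[
(z',w',v')=r(\hat z',\hat w',\hat v'),\qquad (z-z_0,w,v)=r(\hat z,\hat w,\hat v).
\]
On bounded sets, the rescaled coordinate change differs from its linear part by $O(r)$, uniformly. The linear part maps the plane $\hat v'=0$ onto the plane $\hat v=0$, by a map
\[
\Lambda(\hat z',\hat w')=(a\hat z'+b\hat w',\,\mu\hat w').
\]
Here $\Lambda^{\pm1}$ are uniformly bounded, and $|\mu|\ge\theta^{-3}$ by \eqref{gain}. So $\Lambda^{-1}$ maps the bidisc $Q=\{|\hat z|\le1,\ |\hat w|\le\theta^{-1}\}$ into $\{|\hat z'|\le K-1,\ |\hat w'|\le\theta^2\}$, with $K$ uniform.

If $Kr\le\rho$, the rescaled surface $\Gamma_{q,k}$ is a graph of height at most $\eps/(1-\theta)$ over the larger bidisc $\{|\hat z'|\le K,\ |\hat w'|\le\theta\}$. On this graph,
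\[
(\hat z,\hat w)=\Lambda(\hat z',\hat w')+O(r+\eps),\qquad \hat v=O(r+\eps).
\]
For small $r_0$ and $\eps$, Cauchy's estimates and the contraction principle invert the first relation over $Q$. The piece of $\Gamma_{q,k}$ through $q$ is then a graph $\hat v=g(\hat z,\hat w)$ over $Q$ with $|g|\le1$. It contains $M$ near $q$ up to $O(t^{k+1})$. Hence, for $j\le k$, the $j$-th Taylor coefficient of $g(0,\cdot)$ is $a_{p,j}(z_0)r^{j-1}$. By Cauchy's estimate its norm is at most $\theta^j$. The maximum principle in $z_0$ gives \eqref{boot}.

\emph{Step 3: convergence.} Choose $k_0$ with $\theta^{k_0}\le\eps/2$, and then $r_1\le r_0$ with $B_{k_0}(r_1)\le\eps/2$. For $r\le r_1$ and any $k$, \eqref{boot} shows that $B_k(r)\le\eps$ implies $B_k(r)\le\eps/2$. As $B_k$ is continuous and $B_k(0)=0$, we get $B_k(r_1)\le\eps$ for all $k$. So $v=\sum_j a_{p,j}(z)w^j$ defines a surface $\Gamma_p$ of uniform size, with uniform bounds. It has contact of infinite order with $M$ along the plaque of $p$.

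For $q\in M$ near $p$, the surface $\Gamma_q$ is a bounded graph $v=g_q(z,w)$ in the chart $\Phi_p$, over a ball of uniform radius about $q$. Since $\mathcal D^jv(q)=\partial_w^jg_q(q)$, we have $|\mathcal D^jv|\le C^{j+1}j!$ near $p$. In Taylor's formula
\[
v(z,t)-\sum_{j\le k}a_{p,j}(z)w(z,t)^j=\int_0^t\frac{(w(z,t)-w(z,s))^k}{k!}\,\mathcal D^{k+1}v(z,s)\,w_s(z,s)\,ds
\]
the remainder therefore tends to zero for small $z,t$. Thus $M\subset\Gamma_p$ near $p$. A germ of smooth surface containing a germ of $M$ is unique, by the identity theorem, so these germs glue.
\end{proof}

\begin{Cor}\label{analytic}
Let $M$ be a chaotic Levi-flat hypersurface of a complex surface $X$.
\begin{enumerate}
\item Every $\Cont^\infty$ CR map from $M$ to a complex manifold extends holomorphically near $M$.
\item The Levi foliation extends holomorphically near $M$, and $M$ is real analytic.
\end{enumerate}
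\end{Cor}

\begin{proof}
For (1), apply Proposition \ref{surface} to the graph of the map. The surface obtained projects biholomorphically onto a neighbourhood of $M$, after shrinking. The tangent lines of the leaves form a CR section of $\mathbb P(TX)|M$, so (1) extends the foliation.

Choose, uniformly, holomorphic discs through the points $p\in M$ transverse to the foliation. Give them coordinates $w$ with $|\partial_w|=1$ at $p$, such that the trace $\gamma_p$ of $M$ satisfies $|\im w|\le C|w|^2$. Since $\re P$ is harmonic, \eqref{gain} gives a point $q$ on the circle $|z|=\rho$ in the plaque of $p$ with $|\partial_t|(q)\le\theta^3|\partial_t|(p)$. On a disc of uniform radius, the holonomy $h$ from $p$ to $q$ is then injective and satisfies $|h(w)|\le\theta|w|$.

Iterating, we obtain univalent maps $h_n$ on a fixed disc, with $h_n'(0)$ real and tending to $0$, and with $|\im h_n|\le C|h_n|^2$ on $\gamma_p$. By Koebe's theorem a subsequence of $h_n/h_n'(0)$ converges to a univalent function. This function is real on $\gamma_p$. So $\gamma_p$ is real analytic, and so is $M$.
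\end{proof}

Thus $M$ is covered by \emph{adapted charts}: bidiscs with coordinates $(z,w)$, $w=x+iy$, in which $\F=\{dw=0\}$ and $M=\{y=0\}$. The next statement is now that of \cite{Br3,Ca,LN}. We recall its short proof.

\begin{Cor}\label{extension}
$M$ has a defining function $r$ such that $-\log|r|$ is strictly psh near $M$, off $M$. Every relatively compact component $D$ of $X\setminus M$ is 1-convex, and $\F$ extends to $D$ with finitely many singular points. If $X$ is compact, $X\setminus M$ has two components.
\end{Cor}

\begin{proof}
Choose $r$ so that $r=ye^{-\psi}$ in adapted charts, where $\psi$ extends the weight of Theorem \ref{positive}. Then
\[
\ddb(-\log|r|)=\frac{i\,dw\wedge d\bar w}{4y^2}+\ddb\psi
\]
is positive for small $y\ne0$. So $D$ is 1-convex. It has one end, which gives the last assertion. Take holomorphic functions $f,g$ on $D$ with $df\wedge dg\not\equiv0$ and $df|T\F\not\equiv0$. The slope $m=dg/df$ of the leaves extends meromorphically to $D$ by \S\ref{convex}(b), and $dg-m\,df$ defines the extension.
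\end{proof}

\begin{proof}[Proof of Theorem \ref{kodaira}]
An ample bundle on a projective surface restricts to a $\Cont^\infty$-ample bundle. Conversely, let $M\subset\CP^n$. By Proposition \ref{surface}, $M$ is a hypersurface in a connected surface $V\subset\CP^n$. By Corollary \ref{extension}, $\{|r|<\eps\}\Subset V$ has strictly pseudoconcave boundary. Andreotti's theorem \cite{An} says that the field of meromorphic functions on such a $V$ has transcendence degree at most $2$. So the Zariski closure of $V$ is an irreducible surface $Y$.

The inclusion $V\to Y$ lifts to the normalization of $Y$. The lift is an injective holomorphic map of normal surfaces, hence an open embedding. Resolving the singularities does not affect its image. The last assertion follows from Corollaries \ref{analytic} and \ref{extension}.
\end{proof}

\section{A Bogomolov type inequality}

In this section $D$ is a relatively compact domain with real analytic Levi-flat boundary $M$. We assume that the Levi foliation extends to a holomorphic foliation $\F$ near $\overline D$, with finitely many singular points, all in $D$. We make no dynamical assumption. We choose adapted charts and a defining function $r$ so that $y>0$ and $r>0$ on $D$.

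A nowhere vanishing section $e$ of $TM/T\F$ defines a class $c_1(N,e)\in H^2(\overline D,M)$, whose square we denote by $N^2$. For a real divisor $\Delta$ with compact support in $D$, put $(N-\Delta)^2=N^2-2N\cdot\Delta+\Delta^2$.

\begin{Thm}\label{inequality}
Let $\Delta=\sum a_jC_j$ be a real divisor supported on a compact invariant curve in $D$ with simple normal crossings, with all $a_j\le1$. Then $\GV(M)\ge4\pi^2(N-\Delta)^2$. If equality holds, $M$ is transversely projective.
\end{Thm}

The foliation is given by an $N$-valued holomorphic 1-form, written $\omega\otimes\epsilon$ in a local holomorphic frame $\epsilon$ of $N$. For a smooth metric $h$ on $N$ with $|\epsilon|_h^2=e^\phi$, define global smooth forms
\[
\Theta(h)=\ddb\phi,\qquad S(h)=\tfrac i2e^\phi\,\omega\wedge\bar\omega,\qquad E(h)=\ddb S(h)-\Theta(h)\wedge S(h).
\]
Clearly $S\ge0$ and $S\wedge S=0$. At a regular point we can take $\omega=dw$, and then
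\begin{equation}\label{E}
E=i\partial\phi\wedge\dbar\phi\wedge S .
\end{equation}
So $E\ge0$ everywhere, and $E=0$ means that $\phi$ depends only on $w$. In that case $\Theta=S$ means that $e^\phi|dw|^2$ has curvature $-1$.

We prove Theorem \ref{inequality} by means of three lemmas.

\subsection{Model metrics}
A \emph{model metric} is a smooth metric $h_0$ on $N|D$ whose weight in each adapted chart, with $\omega=dw$, is
\[
\phi_0=-2\log y+y^2q,\qquad q\ \text{smooth up to } M.
\]
Two adapted charts are related by $\tilde w=g(w)$, with $g$ real and increasing on the real axis. The following function is smooth across $y=0$:
\begin{equation}\label{change}
\frac{y\,g'(w)}{\im g(w)}=1+iy\,\frac{g''(x)}{g'(x)}+O(y^2).
\end{equation}
Its modulus is $1+O(y^2)$. Patching the weights of the metrics $|dw|^2/y^2$ by a partition of unity therefore gives a model metric. We write $\Theta_0=\Theta(h_0)$ and $S_0=S(h_0)$.

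\begin{Lem}\label{model}
For every model metric, the forms $\Theta_0-S_0$, $\ddb S_0$ and $\Theta_0^2$ are smooth on $\overline D$, and
\[
\int_D\ddb S_0=0,\qquad \int_D\Theta_0^2=4\pi^2N^2-\GV(M).
\]
\end{Lem}

\begin{proof}
Put $S_P=\frac i2y^{-2}dw\wedge d\bar w$. Then $\Theta_0=S_P+\ddb(y^2q)$ and $S_0=S_P+\tilde q\,i\,dw\wedge d\bar w$, with $\tilde q$ smooth up to $M$. Also $S_P\wedge\ddb(y^2q)=y^2S_P\wedge\ddb q$. This gives the smoothness. The form $\dbar S_0=\dbar\tilde q\wedge i\,dw\wedge d\bar w$ pulls back to zero on $M$, so Stokes' theorem gives the first integral.

The Chern connection $\nabla_0$ has connection form $i\,dw/y+\partial(y^2q)$ and curvature $F_0=i\Theta_0$. Put $\gamma=\sum\chi_\nu\,i\,dw_\nu/y_\nu$, where the $\chi_\nu$ are supported in adapted charts and have sum $1$ near $M$. By \eqref{change}, the connection $\nabla=\nabla_0-\gamma$ has, near $M$, the form $b\,dw+\partial(y^2q)$, with $b$ smooth up to $M$ and real on $M$. So $\nabla$ is smooth on $\overline D$.

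Let $F=F_0-d\gamma$ be its curvature. Since $\gamma$ is locally a multiple of $dw$, we have $\gamma\wedge d\gamma=0$, and hence $F_0^2-F^2=2\,d(\gamma\wedge F_0)$. Moreover
\[
dw\wedge\Theta_0=i\,dw\wedge(2y\,\partial q\wedge\dbar y+y^2\partial\dbar q).
\]
Thus $\gamma\wedge F_0$ is smooth on $\overline D$ and pulls back to zero on $M$. It follows that $\int\Theta_0^2=-\int F^2$.

On $M$ write $e=f\partial_x$. Then $\nabla e=-\eta\otimes e$, where $-\eta=df/f+b\,dx$. The defining form $\alpha=dx/f$ satisfies $d\alpha=\eta\wedge\alpha$. Let $F_1$ be the curvature of a connection on $\overline D$ for which $e$ is parallel along $M$. Then $\int F_1^2=-4\pi^2N^2$, and Stokes' theorem gives $\int(F^2-F_1^2)=\int_M\eta\wedge d\eta$.
\end{proof}

\subsection{A Liouville equation}
Let $s_j$ be a section defining $C_j$, with a metric such that $|s_j|\le1$ everywhere and $|s_j|=1$ near $M$. Let $\vartheta_j$ be the smooth compactly supported form equal to $-\ddb\log|s_j|^2$ off $C_j$. Put $\Omega_0=\Theta_0+\sum a_j\vartheta_j$. By Lemma \ref{model} and the Poincar\'e--Lelong formula,
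\begin{equation}\label{number}
\int_D\Omega_0^2=4\pi^2(N-\Delta)^2-\GV(M).
\end{equation}
Fix a hermitian form $\kappa$ on $\overline D$; it need not be closed. For $0<\eps\le1$ and a function $u$ on $D$, put
\[
\lambda_j=\log\frac{|s_j|^2+\eps}{1+\eps}\le0,\qquad \ell=\sum a_j\lambda_j,\qquad h=h_0e^{u-\ell},
\]
\[
\Omega=\Omega_0+\ddb u,\qquad R=\Omega-S(h).
\]
The functions $\lambda_j$ vanish in a fixed collar of $M$.

\begin{Lem}\label{solve}
There is $u\in\Cont^\infty(D)$ with $R\wedge\kappa=0$ and
\begin{equation}\label{barrier}
\sum\lambda_j-Cr\le u\le Cr .
\end{equation}
Here $C$ is independent of $\eps$, and of the $a_j\le1$ in a bounded set. Moreover $|\nabla^ku|=O(r^{7/4-k})$ near $M$ for $k=0,1,2$.
\end{Lem}

\begin{proof}
Put
\[
Lu=\frac{\ddb u\wedge\kappa}{\kappa^2},\qquad V=\frac{S_0\wedge\kappa}{\kappa^2}\ge0,\qquad f=\frac{(S_0-\Omega_0)\wedge\kappa}{\kappa^2}.
\]
The function $f$ is smooth on $\overline D$, and the equation is
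\begin{equation}\label{pde}
Lu=V(e^{u-\ell}-1)+f .
\end{equation}
Let $G$ solve $LG=-1$, $G|M=0$, so that $0<G\le Cr$ in $D$.

For large $K$, the function $KG$ is a supersolution. Indeed, for $u=KG$ the right side of \eqref{pde} is at least $f$ in the collar and at least $f-V$ elsewhere, so it is at least $-K$. The function $\sum\lambda_j-KG$ is a subsolution. For it, $u-\ell\le0$ because $a_j\le1$, so the right side is at most $f$. The left side is at least $K-C$, because $\ddb\lambda_j\ge-C\kappa$ uniformly in $\eps$.

Solve \eqref{pde} between these two functions on the domains of a smooth exhaustion of $D$, with boundary value $0$. Interior estimates give a limit $u$ satisfying \eqref{barrier}.

In the collar the equation reads $Lu=\tilde Vu+f$, with $\tilde V=V(1+O(r))$. Put $m=i\partial r\wedge\dbar r\wedge\kappa/\kappa^2>0$. Then
\[
\tilde V=r^{-2}\big(2m+O(r)\big),\qquad Lr^{7/4}=r^{-1/4}\big(\tfrac{21}{16}m+O(r)\big).
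\]
So $(L-\tilde V)r^{7/4}\le-c\,r^{-1/4}$ in a smaller collar, with $c>0$. Since $u\to0$ at $M$, the maximum principle gives $u=O(r^{7/4})$. On balls of radius comparable to $r$, rescaled to unit size, the equation has uniformly smooth coefficients. Interior estimates there give the bounds on the derivatives.
\end{proof}

\subsection{The integral formula}
Put
\begin{equation}\label{delta}
\delta_j=\vartheta_j+\ddb\lambda_j=\frac{\eps\, i\langle\nabla s_j\wedge\nabla s_j\rangle}{(|s_j|^2+\eps)^2}+\frac{\eps\,\vartheta_j}{|s_j|^2+\eps},
\end{equation}
so that $\Omega=\Theta(h)+\sum a_j\delta_j$.

\begin{Lem}\label{identity}
For the solution of Lemma \ref{solve},
\[
\GV(M)-4\pi^2(N-\Delta)^2=\int_D|R|^2\,d\mathrm{vol}_\kappa+2\int_DE(h)-2\sum a_j\int_D\delta_j\wedge S(h).
\]
\end{Lem}

\begin{proof}
Write $S=S(h)$. The real $(1,1)$-form $R$ is primitive, so $R^2=-|R|^2d\mathrm{vol}_\kappa$. Since $S^2=0$,
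\begin{equation}\label{pointwise}
\Omega^2=R^2+2\,\Omega\wedge S=-|R|^2d\mathrm{vol}_\kappa+2\,\ddb S-2E(h)+2\sum a_j\delta_j\wedge S .
\end{equation}
Let $\chi_\tau=\chi(r/\tau)$, where $\chi$ is non-decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The form $\ddb\chi_\tau$ is $O(\tau^{-2})$ and is supported in a shell of volume $O(\tau)$. The derivatives of $r$ along the leaves are $O(r)$, so $\ddb\chi_\tau\wedge dw\wedge d\bar w=O(1)$. Hence $\ddb\chi_\tau\wedge S_0$ and $\ddb\chi_\tau\wedge\Omega_0$ are $O(\tau^{-2})$. Integrating by parts and using Lemma \ref{solve},
\begin{align*}
\int\chi_\tau\,\ddb(S-S_0)&=\int(e^u-1)\,\ddb\chi_\tau\wedge S_0=O(\tau^{3/4}),\\
\int\chi_\tau\,(\Omega^2-\Omega_0^2)&=\int u\,\ddb\chi_\tau\wedge(2\Omega_0+\ddb u)=O(\tau^{1/2}).
\end{align*}
Multiply \eqref{pointwise} by $\chi_\tau$, integrate, and let $\tau\to0$. The result follows from Lemma \ref{model}, \eqref{number} and monotone convergence.
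\end{proof}

\begin{proof}[Proof of Theorem \ref{inequality}]
Because $C_j$ is invariant, $\nabla s_j\wedge\omega=O(|s_j|)$. By \eqref{barrier} and \eqref{delta},
\[
|\delta_j\wedge S(h)|\le C\,\frac{\eps}{|s_j|^2+\eps}\prod_k|s_k|^{-2\max(a_k,0)},
\]
and $\delta_j$ is supported in a fixed compact set. If all $a_k<1$, the product is integrable, so the last term in Lemma \ref{identity} tends to zero with $\eps$. This proves the inequality in that case. In general, apply it to $t\Delta$ and let $t\uparrow1$.

Suppose that equality holds. Take $t_n\uparrow1$, and $\eps_n$ so small that the last term in Lemma \ref{identity} for $t_n\Delta$ tends to zero. For the corresponding solutions $u_n$, both $\int|R|^2$ and $\int E$ tend to zero. In the collar, the $u_n$ solve the same equation and satisfy $|u_n|\le Cr$. A subsequence converges there locally smoothly. The limit is a metric $h=h_0e^u$ with $E(h)=0$, $\Theta(h)=S(h)$ and $|u|\le Cr$.

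In an adapted chart, $h$ is therefore a metric of curvature $-1$ on a half disc in the $w$-plane, asymptotic to $|dw|^2/y^2$. By Liouville's theorem it is the pull-back of the Poincar\'e metric under a holomorphic map $g$ to the upper half plane $\HH$, unique up to $\PSL(2,\R)$.

We now use the reflection principle of Kraus, Roth and Ruscheweyh \cite{KRR}. It states that a holomorphic map $g\colon\D\to\D$ with $|g'|/(1-|g|^2)\to\infty$ at every point of an open boundary arc extends holomorphically across the arc and maps it into $\partial\D$. After conformal changes of variable, our $g$ extends across $y=0$ and maps it into $\partial\HH$. Its derivative does not vanish there, because it maps $\{y>0\}$ into $\HH$. These maps form a transversely projective atlas of $M$.
\end{proof}

\section{Proof of Main Theorem}

By Corollaries \ref{analytic} and \ref{extension}, $D$ is 1-convex and we are in the setting of \S4. Let $C=\sum C_j\subset A$ be the union of all compact invariant curves in $D$. We first treat the projective case.

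\begin{Prop}\label{converse}
If $M$ is transversely projective, there is a real divisor $\Delta'$ supported on $C$ with $4\pi^2(N-\Delta')^2\ge\GV(M)$.
\end{Prop}

\begin{proof}
Put $D^\circ=D\setminus(C\cup\Sing\F)$ and $A'=A\cup\Sing\F$, and take $\varrho$ as in \S\ref{convex}(d).

\emph{Step 1: the projective structure extends to $D^\circ$.} In adapted charts, the Schwarzian derivatives of the projective coordinates form a $\Cont^\infty$ CR section of a holomorphic affine bundle defined near $M$. It is real analytic by Corollary \ref{analytic}(1). So the projective coordinates extend to local holomorphic first integrals $g$. We may assume that they map the side of $D$ into $\HH$.

Take a holomorphic vector field $v$ on $D$ that is not everywhere tangent to $\F$, and put $\{g\}=v^3g/vg-\frac32(v^2g/vg)^2$. This expression is M\"obius invariant. It defines a meromorphic function on a collar, which extends to a meromorphic function $\sigma$ on $D$. For a local submersive first integral $w$, put $q_w=(\sigma-\{w\})/(vw)^2$.

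These functions transform as Schwarzian derivatives under changes of $w$. In the collar, $q_w$ is the Schwarzian derivative of $g$ with respect to $w$. By the identity theorem, every $q_w$ depends only on $w$. Their poles form an invariant curve that misses the collar. Its closure is a compact curve by the Remmert--Stein theorem, so it lies in $C$. Solving the Schwarzian equations, we extend our atlas to an atlas of submersive first integrals on $D^\circ$, with values in $\CP^1$ and M\"obius transitions.

\emph{Step 2: it takes values in $\HH$.} A Morse perturbation of the proper strictly psh function $\log\varrho$ on $D\setminus A'$ has critical points of index at most $2$. So $D\setminus A'$ is obtained from a neighbourhood of the end of $D$ by attaching cells of dimension at least $2$. Hence the fundamental group of the collar surjects onto $\pi_1(D\setminus A')$, and so onto $\pi_1(D^\circ)$. The monodromy thus lies in $\PSL(2,\R)$.

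The set $Z$ of points whose value is not in $\HH$ is therefore well defined. It is closed in $D^\circ$, is a union of plaques, and misses the collar. By the maximum principle on plaques, $\varrho$ has no positive maximum on the compact set $\overline Z$. So $Z\subset A'$. A component of $A$ that contains a plaque belongs to $C$, so $Z$ is empty.

\emph{Step 3: a positive current.} Pulling back the Poincar\'e metric gives a metric $h$ on $N|D^\circ$ with $\Theta(h)=S(h)\ge0$. Choose a model metric $h_0$ equal to $h$ near $M$. For $\Delta'=\sum b_jC_j$ put
\[
\Omega_0=\Theta_0+\sum b_j\vartheta_j,\qquad u=\log(h/h_0)+\sum b_j\log|s_j|^2 .
\]
Then $\Omega_0+\ddb u=\Theta(h)$ on $D^\circ$.

At a regular point of $\F$ on $C=\{w=0\}$, the Ahlfors--Schwarz lemma bounds $h$ by the complete hyperbolic metric of a punctured disc. So for $b_j=1$ the function $u$ is bounded above there. It extends across $C$, and across the finitely many singular points, to an $\Omega_0$-psh function. By Siu's decomposition we can lower the $b_j$ so that $\Omega_0+\ddb u$ remains positive and has no mass on any curve. Then $\Delta'-N$ has non-negative degree on every component of $A$. The function $u$ is bounded above, is smooth off $A'$, and vanishes near $M$.

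\emph{Step 4: $\int\Omega_0^2\ge0$.} Take a divisor supported on $A$ with positive degree on each component of $A$. By \S\ref{convex}(c) and (d), its line bundle has a curvature form $\beta\ge0$ on $D$. For $\eps>0$, \S\ref{convex}(c) gives a smooth function $\varphi$ near $A'$ with $\Omega_0+\eps\beta+\ddb\varphi\ge0$.

For large $K$, the regularized maximum of $u+\eps\log\varrho$ and $\varphi-K$ equals the second function near $A'$, and equals the first outside a small neighbourhood of $A'$. It thus defines a smooth function $u_\eps$ on $D$ with $\Omega_0+\eps\beta+\ddb u_\eps\ge0$. Let $D'\Subset D$ be a large smooth domain. Near $\partial D'$ we have $u_\eps=\eps\log\varrho$, so by Stokes' theorem
\[
0\le\int_{D'}(\Omega_0+\eps\beta+\ddb u_\eps)^2=\int_{D'}\Omega_0^2+O(\eps).
\]
Outside $D'$ we have $\Omega_0^2=S(h)^2=0$. The proposition now follows from \eqref{number}.
\end{proof}

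\begin{proof}[Proof of Main Theorem]
For a smooth invariant curve, $N\cdot C_j-C_j^2$ is a sum of positive integers, one for each singular point of $\F$ on $C_j$ \cite[Chapter 2]{Br2}. The crossings of $C$ are singular points, so $N\cdot C_j\ge C\cdot C_j$. Hence $(\Delta-C)\cdot C_j\ge0$ for all $j$, and $\Delta\le C$ by \S\ref{convex}(a). Theorem \ref{inequality} gives the inequality, and shows that equality makes $M$ transversely projective.

Conversely, let $M$ be transversely projective, and take $\Delta'$ from Proposition \ref{converse}. Since $N-\Delta$ is orthogonal to every $C_j$,
\[
(N-\Delta')^2=(N-\Delta)^2+(\Delta-\Delta')^2\le(N-\Delta)^2 .
\]
So $4\pi^2(N-\Delta)^2\ge\GV(M)$, and equality holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
Apply the Main Theorem to the two components of $X\setminus M$ and add. They induce opposite orientations on $M$, and their relative Chern numbers add up to $(N-\Delta)^2$.
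\end{proof}

The following domains fill a variant of Hirsch's foliation \cite{Hi}.

\begin{Ex}\label{exotic}
Foliate $\CP^1\times\overline\D\ni(z,w)$ by $dw=0$. Blow up twice over the origin, so that $z$ and $\xi_0=w/z^2-1$ are coordinates near the proper transform of $\{w=z^2\}$. Put $t_0=z\sqrt{1+\xi_0}$, so that $w=t_0^2$. For $j=1,2,3$ put $\xi_j=z-3j$ and $t_j=w$. The four bidiscs $\{|\xi_j|<1/2,\ |t_j|\le1\}$ are disjoint, and the foliation is $dt_j=0$ on each of them.

Let $m$ be an automorphism of $\D$ that is not a rotation. Remove the sets $\{|\xi_j|\le1/8\}$, and glue the remaining parts of the bidiscs by
\[
\xi_0\xi_1=\tfrac1{16},\quad t_1=t_0;\qquad\qquad \xi_2\xi_3=\tfrac1{16},\quad t_3=m(t_2).
\]
The result is a compact complex surface with connected real analytic Levi-flat boundary $M$. The gluing maps extend holomorphically past the boundary, so it is the closure of a domain in a larger surface.

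The holonomy pseudogroup of $M$ is generated by $w\mapsto w^2$ and $m$ on the unit circle. The total mass of an invariant measure would equal twice itself, so $M$ is chaotic. A transverse projective structure would have a continuous Schwarzian $q$ in the angular coordinate $x$, with $q(x)=4q(2x)$. Then $q=0$. The lift of $m$ to the $x$-line would be a M\"obius diffeomorphism of $\R$, hence affine, and $m$ would be a rotation. So $M$ is not transversely projective, and the inequality of the Main Theorem is strict.
\end{Ex}

\section{Levi-flats in compact surfaces}

If $M\subset X$ is chaotic, no invariant compact curve meets $M$, since such a curve would be a compact leaf. Theorem \ref{inequality} with $\Delta=0$, applied to both sides, gives $N^2\le0$ on $X$ itself.

\begin{Lem}\label{metric}
If $M$ is chaotic, $\F$ has no smooth holonomy invariant transverse hermitian metric on the complement of a proper analytic subset of $X$.
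\end{Lem}

\begin{proof}
The subset meets each plaque of $M$ in a discrete set, which does not disconnect the plaque. So the norm of $\partial_t$ would be a positive continuous function of $t$ alone, and would define a transverse invariant measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
Suppose that $M$ is chaotic.

(1) Since $\F$ is not the ruling, the vertical tangent bundle maps non-trivially to $N$. That bundle has square zero and positive degree on the fibres, so it is pseudoeffective. Hence so is $N$. As there are no negative curves, $N$ is nef and $\Delta=0$. Corollary \ref{compact} gives the claim.

(2) If the Picard number is one, $N^2\le0$ makes $N$ numerically trivial, so $N$ has a flat metric. Comparing it with the metric of Theorem \ref{positive} gives a function on $M$ that is strictly subharmonic along the leaves. This is impossible at its maximum.

On a torus, $\F$ is given by $a\,dz+b\,dw$, where $a,b$ are sections of $N$ with $N^2$ common zeros. So they have none, and $[a:b]$ is a holomorphic map to $\CP^1$. It is constant or factors through a quotient elliptic curve, on which we may take $w$ as coordinate. Thus $\F$ is defined by a closed meromorphic form $\eta$, namely $dw$ or $dz+(b/a)\,dw$. The metric $|\eta|^2$ contradicts Lemma \ref{metric}.

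(3) Put $P=-(K_X+B)$. Let $C$ be the union of the invariant curves, and let $X\to X_0$ be its analytic contraction. For a class $L$, let $L_0$ be its projection orthogonal to the components of $C$. By \S\ref{convex}(a), $L_0-L$ is effective if $L$ has non-negative degree on these components. Hence the projection preserves effectivity, pseudoeffectivity, bigness and nefness.

Write $B=B'+B''$, where $B''$ is the part supported on $C$. Then $(B'+P)_0=B'+P+Z$ with $Z\ge0$, so $(K_X)_0=K_X+B''-Z$. Since $B''-Z\le B$, the surface $X_0$ is numerically log terminal, and so has quotient singularities \cite[Chapter 4]{KM}. These are rational, so $C$ has simple normal crossings. Corollary \ref{compact} applies without blowing up, and gives $N_0^2\le0$.

Let $K=K_X+N$ be the canonical bundle of $\F$. It is pseudoeffective by Miyaoka's theorem \cite[Chapter 7]{Br2}, since $\F$ is not a pencil of rational curves. So $N=K+B+P$ is pseudoeffective too.

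We claim that $K_0$ and $N_0$ are nef. Let $\Gamma\not\subset C$ be an irreducible curve. If $\Gamma_0^2\ge0$, then $\Gamma_0$ is nef, and both classes are non-negative on $\Gamma$. Suppose $\Gamma_0^2<0$. The curve is not invariant, so the tangency formula \cite[Chapter 2]{Br2}, applied in the uniformizing charts of $X_0$, gives $(K_0+\Gamma_0)\cdot\Gamma_0\ge0$. The coefficients of $B$ are less than $1$, so $B_0\cdot\Gamma_0\ge\Gamma_0^2$. The claim follows.

Now $N_0-K_0$ is pseudoeffective, so
\[
0\le K_0^2\le K_0\cdot N_0\le N_0^2\le0 .
\]
Thus $K$ is not big, and $\F$ is not of general type. By the classification of Brunella, McQuillan and Mendes \cite[Chapters 6, 8, 9]{Br2}, one of the following holds birationally:
\begin{itemize}
\item $\F$ is a fibration;
\item $\F$ is a Hilbert modular foliation;
\item a pull-back of $\F$ by a generically finite map is defined by a closed rational form $\eta$;
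\item $\F$ has Kodaira dimension one and is transverse to the general fibre of its Iitaka fibration, which is elliptic or rational.
\end{itemize}
Lemma \ref{metric} excludes every case except that of rational fibres. The metrics to use are a metric on the base, the Poincar\'e metric, the sum of $|\eta|^2$ over the sheets, and the flat metrics of area one on the elliptic fibres.

In the remaining case, $X$ has a pencil of rational curves whose general member $\Gamma$ makes $nK-\Gamma$ effective for some $n$. Then $K_0\cdot\Gamma=N_0\cdot\Gamma=0$, and
\[
0\le\Gamma^2-(\Gamma_0-\Gamma)^2=\Gamma_0^2\le nK_0\cdot\Gamma_0=0 .
\]
So $\Gamma_0=\Gamma$ and $\Gamma^2=0$. Hence $\Gamma$ is a smooth rational fibre with $K_X\cdot\Gamma=(K_0-N_0)\cdot\Gamma=0$. This contradicts the adjunction formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
By Theorem \ref{surfaces}, $M$ has a transverse invariant measure. It defines a closed positive current $T\ne0$ directed by the leaves. Since $M$ can be pushed off itself, any two cycles in $M$ have intersection number zero. So $T^2=0$. Also $T$ is nef, because a curve on which it has mass is a leaf.

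(1) These surfaces have a klt boundary $B$ with $-(K_X+B)$ ample. By the cone and base point free theorems \cite{KM}, the nef cone is generated by finitely many semiample classes. So $T$ is orthogonal to the fibres of a fibration $f\colon X\to\CP^1$. Then $f$ is constant on some leaf $\Gamma$, which is therefore compact. We have $\Gamma^2=0$ and $K_X\cdot\Gamma<0$, so $\Gamma\simeq\CP^1$. By Reeb's stability theorem, $M$ fibres over a circle with the leaves as fibres. The leaves are homologous to $\Gamma$, so they are fibres of $f$.

(2) The class of $T$ is that of $i\,dw\wedge d\bar w$ for a linear form $w$, and $T\wedge i\,dw\wedge d\bar w$ has total mass zero. So some leaf is a complex line $dw=0$. Its closure is an elliptic curve $E$, or a translate of a real 3-dimensional subtorus, which must equal $M$.

Suppose that $M\supset E$ is real analytic, and let $f\colon X\to\Sigma$ be the quotient map with fibre $E$. The slope $p=dw/dz$ of the leaves extends to a holomorphic map from a connected neighbourhood of $M$ to $\CP^1$. It is finite near $E$, hence constant on the nearby fibres. So $p$ is everywhere locally a function of $w$. If $p\equiv0$, the form $dw$ defines the foliation.

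Otherwise $p$ vanishes on $M$ exactly along finitely many fibres, and $f|M$ is a submersion elsewhere. By properness, $f$ maps each neighbourhood in $M$ of such a fibre onto a neighbourhood of its image point. So $(f,p)(M)\subset\Sigma\times\CP^1$ is locally a finite union of graphs, and is thus a compact curve. Near $f(E)$ it is a single graph. Hence $p$ is a meromorphic function on $\Sigma$, and the closed form $dz-dw/p$ defines the foliation.
\end{proof}

We end with two questions that we have not been able to answer.

\begin{Que}
Is every chaotic Levi-flat with a $\Cont^\infty$-ample CR line bundle transversely projective? By Theorem \ref{kodaira} and Corollary \ref{compact}, this asks whether $(N-\Delta)^2\ge0$ always holds on a projective surface. Example \ref{exotic} shows that a filling on one side does not suffice.
\end{Que}

\begin{Que}
By the Main Theorem, a transversely projective chaotic Levi-flat boundary has $\GV\in4\pi^2\Q$. Can $\GV$ vary continuously in a family of domains with Levi-flat boundary?
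\end{Que}

\end{document}
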